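\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\MC}{\textsc{MaxCut}}
\newcommand{\Yes}{\textsc{Yes}}
\newcommand{\No}{\textsc{No}}

\title{Lower bounds for counting and sampling on lattices:\\ a sharp threshold for Ising spin glasses on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study approximate counting and sampling for Ising models on boxes of $\Z^d$ whose couplings have arbitrary signs and magnitude at most $\beta$. On general graphs of bounded degree, these problems become NP-hard at the critical point of the regular tree. The proofs rely on expanders, which do not fit in a lattice, and it has been unclear whether the critical point of the lattice itself is a computational threshold.

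We show that it is, in every dimension $d\ge2$. Let $\beta_c(d)$ be the critical inverse temperature of the Ising ferromagnet on $\Z^d$. For $\beta<\beta_c(d)$ both problems can be solved in polynomial time, with arbitrary external fields. For every $\beta>\beta_c(d)$ neither can, unless $NP=RP$. When $d\ge3$ the lower bound holds with no field and with couplings in $\{0,\pm\beta\}$. It also rules out estimating a nearest-neighbor correlation to constant accuracy, and approximating the partition function of $n$ spins within a factor $\exp(n^{1-\eta})$. On the square lattice the threshold is Onsager's value $\frac12\ln(1+\sqrt2)$.

Our reduction adapts the competition between a planted cut and a hidden cut that Bez\'akov\'a, Blanca, Chen, \v{S}tefankovi\v{c} and Vigoda (2019) devised for identity testing. In place of their random gadgets we use long ferromagnetic boxes, which we analyze throughout the ordered phase.
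\end{abstract}

\section{Introduction}

This paper concerns the complexity of \emph{approximate counting} and \emph{sampling} for spin systems on the integer lattice. On graphs of bounded degree, several basic spin systems pass from tractable to NP-hard exactly at a phase transition, namely the one on the infinite regular tree. The classical models of statistical physics live on $\Z^d$ and have a different critical point. Does that point also separate easy from hard?

We answer this question for the Ising model with couplings of both signs, that is, for worst-case Ising spin glasses. A \emph{box} $\Lambda\subset\Z^d$ is a product of finite integer intervals, with its nearest-neighbor edges; we write $n=|\Lambda|$. Given couplings $J$ on the edges and fields $h$ on the sites, the \emph{Gibbs distribution} on $\{\pm1\}^\Lambda$ is
\begin{equation}\label{eq:gibbs}
\mu(\sigma)=\frac1Z\exp\Big(\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big),
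\end{equation}
and $Z$ is the \emph{partition function}. Let $\mathcal L(d,\beta)$ be the family of these models with $|J_{uv}|\le\beta$ on every edge. For fixed $d$ and $\beta$ we consider the following problems.
\begin{center}
\fbox{\parbox{0.88\textwidth}{Given a model in $\mathcal L(d,\beta)$ and $\eps>0$, in time polynomial in the input size and $1/\eps$:
\begin{enumerate}
\item (counting) approximate $Z$ within a factor $\mathrm e^{\eps}$, with probability at least $3/4$;
\item (sampling) output a configuration whose law is within total variation distance $\eps$ of $\mu$.
\end{enumerate}}}
\end{center}
An algorithm for the first problem is called an FPRAS. To avoid questions of precision, we take $\mathrm e^{\beta}$ and all weights $\mathrm e^{J_{uv}},\mathrm e^{h_v}$ to be rational.

For graphs of maximum degree $\Delta$, the zero-field antiferromagnet is tractable when $(\Delta-1)\tanh\beta<1$~\cite{SST} and hard when $(\Delta-1)\tanh\beta>1$~\cite{SS,GSV}. The hardness proofs follow Sly's work on the hard-core model~\cite{Sly}. A sharp threshold is also known for models with a bounded spectral range~\cite{EKZ,GKK}. The hard instances in these results are built from random regular graphs or from complete graphs, so they say nothing about $\Z^d$.

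Much less is known under geometric constraints. Barahona~\cite{Bar} proved that finding a ground state is NP-hard on the cubic lattice, and on planar graphs with a field; see also Istrail~\cite{Ist}. These results concern zero temperature or exact computation. At fixed parameters, Goldberg, Jerrum and McQuillan~\cite{GJM} showed that the hard-core model on planar graphs of maximum degree four is hard for fugacity above $312$. Guo and Zhang~\cite{GZ} recently gave an FPRAS on planar graphs for fugacity below $1/1443$, as well as hardness results for planar two-spin systems with no bound on the degree. To our knowledge, no sharp computational threshold for a classical spin system on a lattice has been established.

Let $\beta_c(d)$ be the critical point of the ferromagnet $J\equiv\beta$, $h\equiv0$ on $\Z^d$. Our main result is that it is such a threshold.

\begin{thm}\label{thm:threshold}
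Let $d\ge2$. If $\beta<\beta_c(d)$, counting and sampling for $\mathcal L(d,\beta)$ can be done in polynomial time. If $\beta>\beta_c(d)$, neither can be done in polynomial time unless $NP=RP$.
\end{thm}

The threshold is $\frac12\ln(1+\sqrt2)\approx0.441$ for $d=2$, and numerically about $0.222$ for $d=3$. The tree thresholds for the same degrees are about $0.347$ and $0.203$. Note that the ferromagnet itself has an FPRAS at every temperature~\cite{JS}. Its critical point becomes a computational barrier once negative couplings are allowed.

\subsection{Lower bounds in three or more dimensions}

For $d\ge3$ no external field is needed, and much weaker approximations are already hard.

\begin{thm}\label{thm:3d}
Let $d\ge3$, $\beta>\beta_c(d)$ and $\eta>0$. There is $\eps_0=\eps_0(d,\beta)>0$ such that, unless $NP=RP$, no randomized polynomial time algorithm does any of the following for all models on boxes of $\Z^d$ with $J_{uv}\in\{0,\pm\beta\}$ and $h\equiv0$:
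\begin{enumerate}
\item sample from $\mu$ within total variation distance $1/3$;
\item estimate $\E_\mu[\sigma_u\sigma_v]$ within $\eps_0$, for given neighboring sites $u,v$;
\item approximate $Z$ within a factor $\exp(n^{1-\eta})$.
\end{enumerate}
\end{thm}

Part 3 cannot be strengthened to $\eta=0$. Cutting the box into pieces of constant size approximates $Z$ within $\exp(\eps n)$ for any fixed $\eps>0$.

The plan of the proof comes from the lower bounds for identity testing of Bez\'akov\'a, Blanca, Chen, \v{S}tefankovi\v{c} and Vigoda~\cite{BBCSV}. They attach two terminals to a $\MC$ instance, so that a known cut competes with an unknown one, and they replace each vertex by an expander gadget with two phases. The Gibbs distribution then reveals which cut wins. Their gadgets freeze completely, which requires the product of $\beta$ and the degree to be at least logarithmic in $n$. We keep the competition, but our gadgets must fit in $\Z^d$ and work at a fixed $\beta$ arbitrarily close to $\beta_c(d)$. Our main technical contribution is to show that long ferromagnetic boxes do this (Theorem~\ref{thm:gadget}).

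\subsection{Lower bounds for the square lattice}

In two dimensions the zero-field partition function can be computed exactly in polynomial time (see~\cite{Bar}), so fields are necessary for hardness. Bounded fields suffice.

\begin{thm}\label{thm:2d}
Let $\beta>\beta_c(2)$ and $\eta>0$. Consider models on boxes of $\Z^2$ with $J_{uv}\in\{0,\pm\beta\}$ and $|h_v|\le5\beta$. Unless $NP=RP$, no randomized polynomial time algorithm samples from $\mu$ within total variation distance $1/3$, or approximates $Z$ within a factor $\exp(n^{1-\eta})$.
\end{thm}

\subsection{An algorithm for the high-temperature phase}

\begin{thm}\label{thm:alg}
For $d\ge2$ and $\beta<\beta_c(d)$, there are an FPRAS and a polynomial time sampler for $\mathcal L(d,\beta)$.
\end{thm}

For nonnegative couplings this follows from the correlation inequality of Ding, Song and Sun~\cite{DSS} and spectral independence~\cite{ALO}. We take the same route, checking that their induction can be carried out with signs. Theorems~\ref{thm:3d}, \ref{thm:2d} and~\ref{thm:alg} together give Theorem~\ref{thm:threshold}.

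\medskip
Section~\ref{sec:main} states our main technical theorem, outlines its proof and deduces Theorem~\ref{thm:3d}. Section~\ref{sec:cuts} prepares the cut problem, Section~\ref{sec:proof} gives the reduction, and Section~\ref{sec:gadget} analyzes the gadget. The algorithm is in Section~\ref{sec:alg} and the square lattice is treated in Section~\ref{sec:planar}.

\section{Lower bounds in three or more dimensions}\label{sec:main}

We reduce from the following gap version of $\MC$.

\begin{thm}[\cite{BK}]\label{thm:gap}
There is $\gamma\in(0,1/4]$ for which the following problem is NP-hard. Given a cubic graph $H$ on $N$ vertices and an integer $0\le b\le 3N/2$, distinguish $\MC(H)\ge b+\gamma N$ (a \Yes\ instance) from $\MC(H)\le b-\gamma N$ (a \No\ instance).
\end{thm}

Our main technical result turns the answer into the sign of an average of local correlations.

\begin{thm}\label{thm:main}
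Let $d\ge3$ and $\beta>\beta_c(d)$. There are $c>0$ and a deterministic polynomial time algorithm with the following property. Given $(H,b)$ with $N$ large enough, it outputs a zero-field model on a box of $\Z^d$ with couplings in $\{0,\pm\beta\}$, and $N$ edges $\{a_v,a_v'\}$ of coupling $0$. The average $\Xi=\frac1N\sum_v\sigma_{a_v}\sigma_{a'_v}$ satisfies
\[
\mu(\Xi\ge c)\ge1-\mathrm e^{-cN}\ \text{ on \No\ instances},\qquad
\mu(\Xi\le -c)\ge1-\mathrm e^{-cN}\ \text{ on \Yes\ instances}.
\]
\end{thm}

\subsection{Main result: proof overview}

In the \textsc{TwoLargeCuts} construction of~\cite{BBCSV}, two terminals $s,t$ are joined to every vertex of $H$. The best cut with $s$ and $t$ on the same side is known in advance. The best cut separating them encodes $\MC(H)$. Edges between $s$ and $t$ set the point at which the second overtakes the first. We replace each terminal by an expander and obtain a signed graph $\hat H$ of bounded degree. In any nearly optimal assignment of $\hat H$, most copies of $s$ agree with their copies of $t$ on a \No\ instance, and most disagree on a \Yes\ instance.

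Next we represent each vertex of $\hat H$ by a long ferromagnetic box, called a bar. These bars lie side by side in one layer. Each edge is a bar in a second layer, running in a perpendicular direction. Two crossing bars can be coupled through a constant number of boundary sites, called ports.

Close to $\beta_c$ a bar is far from frozen, and a port agrees with the majority of its bar only slightly more than half the time. What we prove is that the ports behave like independent noisy copies of one hidden sign, up to a factor $\mathrm e^{\pm\delta}$. This is the form of gadget introduced by Sly~\cite{Sly}. Enough ports then simulate an arbitrarily strong coupling between the hidden signs. The errors multiply to $\mathrm e^{O(\delta N)}$, which the gap in Theorem~\ref{thm:gap} absorbs.

The difficulty is that ports lie on a free boundary, where mixing estimates for the bulk do not apply. We avoid such estimates altogether. A bar lies in a half-space behind each of its ports, so monotonicity traps the relevant connection probability between two quantities with the same limit. The only deep input is Bodineau's theorem on slab percolation~\cite{Bod}.

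\subsection{Consequences of the main result: proof of Theorem~\ref{thm:3d}}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
We show that each task solves the problem of Theorem~\ref{thm:gap} with bounded error. Then $NP\subseteq BPP$, which implies $NP=RP$~\cite{Ko}. The failure probability of an estimator can be made negligible by taking medians.

For part 1, the sign of $\Xi$ on one approximate sample gives the answer with probability at least $2/3-\mathrm e^{-cN}$. For part 2, when $N$ is large we have $\E_\mu\Xi\ge c/2$ on \No\ instances and $\E_\mu\Xi\le-c/2$ on \Yes\ instances. So we may take $\eps_0=c/4$ and estimate all $N$ correlations.

For part 3, let $Z'$ be the partition function after the coupling of $\{a_v,a_v'\}$ is changed from $0$ to $\beta$. Then
\[
Z'/Z=\cosh\beta+\sinh\beta\cdot\E_\mu[\sigma_{a_v}\sigma_{a'_v}].
\]
It therefore suffices to approximate partition functions within $\mathrm e^{\eps}$, for a small constant $\eps$. Given a model with $n_0$ sites, place $j=\lceil(n_0/\eps)^{1/\eta}\rceil$ copies side by side, with zero couplings between them. The new partition function is $Z^j$. Approximating it within $\exp((jn_0)^{1-\eta})$ determines $Z$ within $\exp(n_0j^{-\eta})\le \mathrm e^{\eps}$.
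\end{proof}

\section{Two competing cuts in a graph of bounded degree}\label{sec:cuts}

For some absolute constant $D$ and every $N$, one can construct in polynomial time a loopless multigraph $\Gamma$ on $N$ vertices, of maximum degree at most $D$, in which at least $5|Y|$ edges leave every set $Y$ with $|Y|\le N/2$. (Take parallel copies of the edges of an explicit expander~\cite{HLW}.) Its use to reduce degrees in gap problems goes back to~\cite{PY}.

Given $H=(V,E)$ and $b$, the signed multigraph $\hat H$ has vertex set $V\cup S\cup T$, where $S=\{s_v:v\in V\}$ and $T=\{t_v:v\in V\}$. Its edges are:
\begin{enumerate}
\item the edges of $H$, all negative;
\item two negative edges $\{v,s_v\}$ and two negative edges $\{v,t_v\}$ for each $v\in V$;
\item $2N-b$ negative edges of the form $\{s_v,t_v\}$, at most two for each $v$;
\item a copy of $\Gamma$ on $S$ and a copy on $T$, with positive edges.
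\end{enumerate}
It has at most $(D+8)N$ edges. An assignment $x\in\{\pm1\}^{V\cup S\cup T}$ \emph{satisfies} an edge $\{u,u'\}$ if $x_ux_{u'}$ equals the sign of the edge. Let $\sat(x)$ be the number of satisfied edges, and put $\Phi(x)=\frac1N\sum_vx_{s_v}x_{t_v}$.

\begin{lemma}\label{lem:cuts}
Suppose $\sat(x)>\max_y\sat(y)-\gamma N$. Then $\Phi(x)\ge1/2$ on \No\ instances and $\Phi(x)\le-1/2$ on \Yes\ instances.
\end{lemma}

\begin{proof}
Obtain $x'$ from $x$ by giving all of $S$ its majority value $x'_S$ and all of $T$ its majority value $x'_T$. Say $j$ vertices change. We gain at least $5j$ positive edges and lose at most $4j$ negative ones, so $\sat(x')\ge\sat(x)+j$. Hence $j<\gamma N\le N/4$, and $x'$ also satisfies the hypothesis. As $|\Phi(x)-x'_Sx'_T|\le2j/N\le1/2$, it remains to find $x'_Sx'_T$.

An assignment $y$ that is constant on $S$ and on $T$ satisfies all positive edges, so we count negative ones. Let $Y=\{v\in V:y_v=y_S\}$. If $y_S=y_T$, the count is
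\[
\cut_H(Y)+4(N-|Y|)\le4N,
\]
with equality for $Y=\emptyset$. If $y_S\ne y_T$, it is $\cut_H(Y)+2N+(2N-b)$, whose maximum is $4N+\MC(H)-b$. So the first kind of assignment wins by at least $\gamma N$ on a \No\ instance, and the second kind wins by at least $\gamma N$ on a \Yes\ instance. Thus $x'$ is of the winning kind.
\end{proof}

\section{Proof of the main result: Theorem~\ref{thm:main}}\label{sec:proof}

\noindent\textbf{The lattice gadget.} Distances are in the $\ell_\infty$ norm, and the length of a side of a box is its number of sites. A \emph{bar of width $w$} is a box with $d-1$ sides of length $w$ and one side of length between $w$ and $w^3$. A set $P$ of sites of a box $B$, called \emph{ports}, is \emph{$r$-separated} if
\begin{itemize}
\item each port lies on one face of $B$, at distance more than $r$ from all the other faces, and
\item any two ports are at distance more than $2r$.
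\end{itemize}
Let $\mu_B$ be the model on $B$ with $J\equiv\beta$ and $h\equiv0$. For $m\in(0,1)$ define
\[
\nu_m(\tau)=\frac12\sum_{x=\pm1}\prod_{u\in P}\frac{1+mx\tau_u}2,\qquad \tau\in\{\pm1\}^P .
\]
We say that $(B,P)$ is an \emph{$(m,\delta)$-gadget} if $\mathrm e^{-\delta}\le\mu_B(\sigma_P=\tau)/\nu_m(\tau)\le \mathrm e^{\delta}$ for every $\tau$.

\begin{thm}\label{thm:gadget}
Let $d\ge3$ and $\beta>\beta_c(d)$. There is $m\in(0,1)$ such that for all $k\ge1$ and $\delta\in(0,1)$ there are $r$ and $w_0$ with the following property. Every bar of odd width $w\ge w_0$, with any $r$-separated set of at most $k$ ports, is an $(m,\delta)$-gadget.
\end{thm}

We prove this in Section~\ref{sec:gadget}. The next lemma, valid in every dimension, describes what happens when gadgets are joined.

An \emph{assembly} is a model built from disjoint boxes with ports, with coupling $\beta$ on all edges inside each box. Some lattice edges joining ports of different boxes are \emph{links}. A link $e$ has coupling $s_e\beta$ with $s_e=\pm1$, and no port is in two links. Some ports outside the links are \emph{biased} and have field $-\beta$. The other ports are \emph{free}. All remaining couplings and fields are zero. Write $B(u)$ for the box containing $u$, and set
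\[
\theta=\tanh\beta,\qquad\kappa_0=\artanh(\theta m^2),\qquad\kappa_1=\artanh(\theta m).
\]
In the \emph{ideal experiment} we first draw a \emph{phase} $x_B=\pm1$ for each box, with probability proportional to
\begin{equation}\label{eq:ideal}
\exp\Big(\kappa_0\sum_{\text{links }e=\{u,v\}}s_e\,x_{B(u)}x_{B(v)}-\kappa_1\sum_{\text{biased }u}x_{B(u)}\Big).
\end{equation}
We then give the free ports independent spins, with mean $mx_{B(u)}$ at $u$.

\begin{lemma}\label{lem:assembly}
Consider an assembly of $g$ boxes, each an $(m,\delta)$-gadget. The probability under $\mu$ of any event concerning the free ports is at most $\mathrm e^{2\delta g}$ times its probability in the ideal experiment.
\end{lemma}

\begin{proof}
Under $\mu$, the port spins $\tau$ have probability proportional to
\[
\prod_B\mu_B(\tau|_B)\prod_{\text{links }e=\{u,v\}}(1+s_e\theta\tau_u\tau_v)\prod_{\text{biased }u}(1-\theta\tau_u).
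\]
Replacing each $\mu_B$ by $\nu_m$ changes each weight by a factor within $\mathrm e^{\pm\delta g}$, and so each probability by a factor within $\mathrm e^{\pm2\delta g}$. Now expand each $\nu_m$ as a sum over $x_B$, and sum out the ports that are not free. A link contributes $1+s_e\theta m^2x_{B(u)}x_{B(v)}$ and a biased port contributes $1-\theta mx_{B(u)}$. These factors are proportional to those of~\eqref{eq:ideal}.
\end{proof}

\noindent\textbf{Instance construction.} Take $m$ from Theorem~\ref{thm:gadget}. Fix an integer $K$ so large that $\kappa=K\kappa_0$ satisfies
\[
(\cosh2\kappa)^\gamma\ge8\mathrm e\qquad\text{and}\qquad\tanh\kappa\ge1/2.
\]
Apply Theorem~\ref{thm:gadget} with $k=(D+7)K$ and $\delta=m^4/(512(D+12))$ to get $r$ and $w_0$. All of these are constants.

We use one \emph{row} for each vertex of $\hat H$. We use one \emph{column} for each edge of $\hat H$, and one further column, called a \emph{probe}, for each $v\in V$. Let $M$ be the number of columns, so that $3N\le M\le(D+9)N$. Put $w=N+1$, which is odd because $H$ is cubic, and let $I_i=[(i-1)w+1,iw]$. Row $i$ and column $j$ are the boxes
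\[
[1,Mw]\times I_i\times[1-w,0]\times[1,w]^{d-3}
\qquad\text{and}\qquad
I_j\times[1,Mw]\times[1,w]\times[1,w]^{d-3}.
\]
For large $N$ these are disjoint bars of width $w\ge w_0$, and there are at most $(D+12)N$ of them. Every row faces every column across $w^{d-1}$ lattice edges. A \emph{contact} between them consists of $K$ of these edges, used as links of a common sign. We place the following.
\begin{enumerate}
\item The column of an edge $e=\{u,u'\}$ of $\hat H$ has a positive contact with row $u$, and a contact with row $u'$ whose sign is that of $e$.
\item The probe of $v$ has a positive contact with row $s_v$. We also choose one edge $\{a_v,a_v'\}$ between this probe and row $t_v$. It keeps coupling $0$, and its two ends are free ports.
\end{enumerate}
Each bar has at most $k$ ports. For large $N$ we can choose them $r$-separated, by spacing them out in the interior of each crossing. No port is biased. The result is a zero-field assembly of $(m,\delta)$-gadgets in a box of polynomial size.

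\begin{proof}[Proof of Theorem~\ref{thm:main}]
We analyze the ideal experiment on a \No\ instance; the \Yes\ case is symmetric. Let $x$ be the vector of row phases.

Summing~\eqref{eq:ideal} over the phase of the column of an edge $e$ gives $2\cosh2\kappa$ if $x$ satisfies $e$, and $2$ otherwise. Each probe gives the constant $2\cosh\kappa$. So $x$ has probability proportional to $(\cosh2\kappa)^{\sat(x)}$. The hypothesis of Lemma~\ref{lem:cuts} therefore fails with probability at most
\[
2^{3N}(\cosh2\kappa)^{-\gamma N}\le \mathrm e^{-N}.
\]

Given $x$, the phases of the probes are independent, and the probe of $v$ has mean $x_{s_v}\tanh\kappa$. Hence the products $\sigma_{a_v}\sigma_{a'_v}$ are independent, with means $m^2x_{s_v}x_{t_v}\tanh\kappa$. If $\Phi(x)\ge1/2$, then $\E[\Xi\mid x]\ge m^2/4$, and Hoeffding's inequality gives $\Pr[\Xi<m^2/8\mid x]\le \mathrm e^{-m^4N/128}$.

Lemma~\ref{lem:assembly} now yields
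\[
\mu(\Xi<m^2/8)\le \mathrm e^{2\delta(D+12)N}\cdot2\mathrm e^{-m^4N/128}=2\mathrm e^{-m^4N/256}.
\]
The theorem follows with $c=m^4/512$.
\end{proof}

\section{Properties of the lattice gadget}\label{sec:gadget}

We work with the random-cluster representation. Let $p=1-\mathrm e^{-2\beta}$. For a finite graph $G$, the measure $\phi_G$ gives a set $\omega$ of \emph{open} edges probability proportional to $(p/(1-p))^{|\omega|}2^{c(\omega)}$. Here $c(\omega)$ is the number of connected components, or \emph{clusters}. The following facts are standard~\cite{Gri}.

\begin{fact}\label{fact:fk}
\begin{enumerate}
\item Increasing events are positively correlated under $\phi_G$ (the FKG inequality).
\item Let $G'$ be a subgraph of $G$. Given any states of the edges outside $G'$, the configuration on $G'$ stochastically dominates $\phi_{G'}$. It is dominated by the measure in which all vertices that attach $G'$ to the rest of $G$ are wired together. In particular, each edge is open with conditional probability between $\theta$ and $p$.
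\item Giving the clusters of $\omega\sim\phi_B$ independent uniform signs produces a sample of $\mu_B$.
\end{enumerate}
\end{fact}

Let $D_r=[-r,r]^{d-1}\times[0,r]$. If $P$ is $r$-separated in $B$, the sets $D_r(u)=\{z\in B:|z-u|\le r\}$, $u\in P$, are disjoint copies of $D_r$. For $1\le R\le r$, let $A_u^R$ be the event that $u$ is connected to a site at distance $R$. It depends only on the edges of $D_R(u)$. The next lemma holds in every dimension.

\begin{lemma}\label{lem:spins}
Suppose that, with $\phi_B$-probability at least $1-\eps_1$, all ports $u$ for which $A^R_u$ occurs lie in one cluster. Suppose also that for every port $u$,
\[
\E\,\big|\phi_B(A_u^R\mid\text{edges outside }D_r(u))-m\big|\le\eps_2 .
\]
If $\delta\in(0,1)$ and $\eps_1+|P|\eps_2\le\frac\delta2\big(\frac{1-m}2\big)^{|P|}$, then $(B,P)$ is an $(m,\delta)$-gadget.
\end{lemma}

\begin{proof}
Reveal the indicators of the events $A_u^R$ one at a time. By Jensen's inequality, the conditional probability of each one given the earlier ones differs from $m$ by at most $\eps_2$ on average. So the indicators are within total variation distance $|P|\eps_2$ of independent Bernoulli($m$) variables.

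If $A^R_u$ fails, the cluster of $u$ contains no other port. Thus, outside an event of probability $\eps_1$, the ports with indicator $1$ receive one common uniform sign and the others receive independent uniform signs. With independent Bernoulli($m$) indicators this procedure gives exactly $\nu_m$. Hence the law of $\sigma_P$ is within distance $\eps_1+|P|\eps_2$ of $\nu_m$. Finally, $\nu_m(\tau)\ge((1-m)/2)^{|P|}$, so the ratio of the two laws lies in $[1-\delta/2,1+\delta/2]$.
\end{proof}

\subsection{Connections in plates and cubes}

In the rest of this section $d\ge3$ and $\beta>\beta_c(d)$. Constants $C,c>0$ depend only on $d$ and $\beta$. We use the following theorem of Bodineau; see~\cite{Sev} for this formulation and a second proof.

\begin{thm}[\cite{Bod}]\label{thm:slab}
There are $L\ge0$ and $\alpha_0>0$ such that, for every $j$ and every site $z$ of the slab $S_j=[-L,L]^{d-2}\times[-j,j]^2$, we have $\phi_{S_j}(0\leftrightarrow z)\ge\alpha_0$.
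\end{thm}

Put $\ell=2L+1$ and $\alpha=\alpha_0^{2d}$. A \emph{plate} is a box with one side of length $\ell$ and $d-1$ sides of the same odd length $w\ge\ell$.

\begin{lemma}\label{lem:plate}
Any two sites of a plate $\Pi$ are connected with $\phi_\Pi$-probability at least $\alpha$.
\end{lemma}

\begin{proof}
Move from one site to the other by changing one coordinate at a time. A plate has at least two long directions, so two consecutive sites lie in a common copy of $S_{(w-1)/2}$ inside $\Pi$. Both are connected to its center with probability at least $\alpha_0^2$. The FKG inequality combines the $d$ steps.
\end{proof}

Let $Q$ be a cube of odd side $w\ge\ell$ contained in a box $B$. A \emph{$Q$-cluster} is a component of the open edges of $Q$. It is \emph{spanning} if it joins opposite faces of $Q$ in at least $d-1$ of the $d$ directions. The next lemma is a version of the usual slab exploration argument; compare~\cite{Pis}.

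\begin{lemma}\label{lem:cube}
Under $\phi_B$:
\begin{enumerate}
\item for each $z\in Q$ and $R\geq 1$, the probability that the $Q$-cluster of $z$ has diameter at least $R$ and is not spanning is at most $C\mathrm e^{-cR}$;
\item the probability that there are two spanning $Q$-clusters is at most $Cw^{2d}\mathrm e^{-cw}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, the cluster extends at least $R/2$ from $z$ in one of the $2d$ signed directions. By a union bound, suppose it is the positive $i$-th direction. For $0\le j\le R/(2\ell)$, let $Q_j$ be the part of $Q$ where the $i$-th coordinate is at most $z_i+j\ell$. For $j\ge1$ the set $Q_j\setminus Q_{j-1}$ is a plate. Let $E_j$ be the event that the cluster of $z$ within $Q_j$ reaches the top layer of $Q_j$, but does not cross $Q$ in all the other $d-1$ directions. The event to be bounded implies every $E_j$.

Condition on the edges of $Q_{j-1}$, and suppose that $E_{j-1}$ holds. Choose a site in the top layer of $Q_{j-1}$ that is connected to $z$. The edge leading from it into the next plate is open with probability at least $\theta$. Given this, its other end is connected within the plate to two opposite corners of the plate with probability at least $\alpha^2$, by Fact~\ref{fact:fk} and Lemma~\ref{lem:plate}. In that case $E_j$ fails. So all the $E_j$ hold with probability at most $(1-\theta\alpha^2)^{\lfloor R/(2\ell)\rfloor}$.

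For part 2, two spanning clusters cross $Q$ in a common direction $i$, because $2(d-1)>d$. Fix $i$ and two sites $z,z'$ on the bottom face in that direction, and define $Q_j$ as before. Now let $E_j$ be the event that, within $Q_j$, both sites reach the top layer but are not connected to each other. Given the edges of $Q_{j-1}$ and $E_{j-1}$, two open edges into the next plate and a connection inside it occur with probability at least $\theta^2\alpha$. So all the $E_j$ hold with probability at most $(1-\theta^2\alpha)^{\lfloor(w-1)/\ell\rfloor}$. Sum over $i$, $z$ and $z'$.
\end{proof}

\subsection{Nearly independent ports: proof of Theorem~\ref{thm:gadget}}

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
We verify the two hypotheses of Lemma~\ref{lem:spins}. Let $B$ be a bar of odd width $w\ge2r+1$, where $r\ge\max\{R,\ell\}$.

\emph{One large cluster.} List the cubes of side $w$ contained in $B$ in their natural order. There are at most $w^3$ of them. The intersection of two consecutive cubes contains $\lfloor(w-1)/\ell\rfloor$ disjoint plates. By Lemma~\ref{lem:plate} and Fact~\ref{fact:fk}, except with probability $C\mathrm e^{-cw}$, one of these plates contains an open path between opposite corners. Such a path belongs to a spanning cluster of both cubes.

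With part 2 of Lemma~\ref{lem:cube}, this shows that all spanning clusters of all the cubes lie in a single cluster of $B$, except with probability $Cw^{2d+3}\mathrm e^{-cw}$. Each $D_r(u)$ lies in one of the cubes. By part 1 of the lemma, the probability that $A_u^R$ occurs while $u$ is not in a spanning cluster of that cube is at most $C\mathrm e^{-cR}$. We may therefore take
\[
\eps_1=Ck\mathrm e^{-cR}+Cw^{2d+3}\mathrm e^{-cw}.
\]

\emph{Independence.} Let $a(R,r)=\phi_{D_r}(A_0^R)$. By Fact~\ref{fact:fk}, this is nondecreasing in $r$; call its limit $a(R)$. The sequence $a(R)$ is nonincreasing; call its limit $m$. Since $D_r$ contains a plate of width $2r+1$ through the origin, $m\ge\alpha$. Since all edges at the origin may be closed, $m\le1-(1-p)^{2d}$. So $m\in(0,1)$, and it depends only on $d$ and $\beta$.

For a port $u$, let $q_u$ be the conditional probability of $A_u^R$ given the edges outside $D_r(u)$. Fact~\ref{fact:fk} gives $q_u\ge a(R,r)$ always. On the other hand, $u$ lies on a face of $B$, so $B$ is contained in a copy of $D_{r'}$ centered at $u$ for large $r'$. Fact~\ref{fact:fk} then gives $\E q_u=\phi_B(A_u^R)\le a(R)$. Hence
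\[
\E|q_u-m|\le\big(a(R)-a(R,r)\big)+|a(R,r)-m|=:\eps_2 .
\]

Choose first $R$, then $r$, then $w_0$ large enough. This makes $\eps_1+k\eps_2\le\frac\delta2(\frac{1-m}2)^k$, and Lemma~\ref{lem:spins} applies.
\end{proof}

\section{Algorithm for the high-temperature phase}\label{sec:alg}

For a model~\eqref{eq:gibbs} on any finite graph, write $m_o(J,h)$ for the mean of $\sigma_o$. Absolute values are taken entrywise. We use Griffiths' inequalities: when all couplings and fields are nonnegative, means and two-point correlations are nondecreasing in each of them.

For $J,f\ge0$, the next lemma is the theorem of Ding, Song and Sun~\cite{DSS}, and the induction below is theirs. Their proof uses the FKG inequality at one point. We replace that step by an exact decomposition into mixtures.

\begin{lemma}\label{lem:dss}
For all real $J,g,f$ and every vertex $o$,
\[
|m_o(J,g+f)-m_o(J,g-f)|\le2m_o(|J|,|f|).
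\]
\end{lemma}

\begin{proof}
We use induction on the number of vertices, and then on the number of nonzero entries of $f$. The case $f=0$ is trivial. Otherwise pick $v$ with $f_v\ne0$. Replacing $f$ by $-f$ if needed, assume $f_v>0$. Let $f'$ be $f$ with this entry set to zero.

Let $\mu_t^\pm$ be the model with field $t$ at $v$ and field $g\pm f'$ elsewhere. Under $\mu_t^\pm$ the mean of $\sigma_v$ is $\tanh(t+a_\pm)$, for constants $a_\pm$. Define $a_0\ge0$ by $\tanh a_0=m_v(|J|,|f'|)$. The induction hypothesis at $v$, with $t=-(a_++a_-)/2$, gives $|a_+-a_-|\le2a_0$. Put
\[
A=\mathrm e^{a_+-a_-},\qquad A_0=\mathrm e^{2a_0}\ge A,\qquad F=\mathrm e^{2f_v}>1,\qquad X=\mathrm e^{2g_v+a_++a_-}.
\]

We look for $\rho\in(0,1)$ and $t\in\R$ such that, for both signs,
\begin{equation}\label{eq:mix}
\mu^\pm_{g_v\pm f_v}=\rho\,\mu_t^\pm+(1-\rho)\,\mu_t^\pm(\,\cdot\mid\sigma_v=\pm1).
\end{equation}
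The law of the other spins given $\sigma_v$ does not depend on the field at $v$, so only the marginals at $v$ need to match. With $Y=\mathrm e^{2t+a_++a_-}$, this means
\[
AY=p_1(\rho):=\rho(1+AFX)-1,\qquad A/Y=p_2(\rho):=\rho(1+AF/X)-1.
\]
As $\rho$ runs from the larger of the zeros of $p_1,p_2$ up to $1$, the product $p_1p_2$ increases from $0$ to $A^2F^2$. So there is $\rho<1$ with $p_1p_2=A^2$ and both factors positive, and this determines $Y$. The average of $p_1$ and $p_2$ is linear in $X+1/X\ge2$, and expanding gives
\[
A^2=(1-\rho)^2+\rho^2A^2F^2-\rho(1-\rho)AF(X+1/X)\le\big(\rho(1+AF)-1\big)^2 .
\]
Since $\rho(1+AF)-1\ge\min\{p_1,p_2\}>0$, we conclude that
\[
\rho\ge\frac{1+A}{1+AF}\ge\frac{1+A_0}{1+A_0F}=:\rho_0 .
\]

Let $M_0=m_o(|J|,|f'|)$, and let $M_1\ge M_0$ be the same mean conditioned on $\sigma_v=1$. Matching marginals at $v$ as above shows that $m_o(|J|,|f|)=\rho_0M_0+(1-\rho_0)M_1$.

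By induction, the means of $\sigma_o$ under $\mu_t^+$ and $\mu_t^-$ differ by at most $2M_0$. Its means under the two conditioned measures in~\eqref{eq:mix} differ by at most $2M_1$. This is clear if $o=v$. Otherwise those measures are models without $v$, with fields $g\pm(f'+J_{v\,\cdot})$, and we use induction and Griffiths' inequalities. By~\eqref{eq:mix}, the difference to be bounded is at most
\[
2\rho M_0+2(1-\rho)M_1\le2\rho_0M_0+2(1-\rho_0)M_1=2m_o(|J|,|f|).\qedhere
\]
\end{proof}

For a distribution on $\{\pm1\}^n$, the \emph{influence matrix} has zero diagonal and entries
\[
\Psi(v,u)=\Pr[\sigma_u=1\mid\sigma_v=1]-\Pr[\sigma_u=1\mid\sigma_v=-1].
\]

\begin{thm}[\cite{ALO}]\label{thm:alo}
Suppose that for $1\le j\le n-1$, after any conditioning that leaves $j+1$ spins unfixed, the largest eigenvalue of the influence matrix is at most $\eta_j$. Then the Glauber dynamics has spectral gap at least $\frac1n\prod_{j=1}^{n-1}(1-\eta_j/j)$.
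\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Conditioning on spins only deletes sites and changes fields. Apply Lemma~\ref{lem:dss} on the unfixed sites other than $v$, with $f=J_{v\,\cdot}$. Together with Griffiths' inequalities, it gives
\[
|\Psi(v,u)|\le\E_{\mu_\Lambda}[\sigma_u\sigma_v],
\]
where $\mu_\Lambda$ is the zero-field ferromagnet with coupling $\beta$.

By Fact~\ref{fact:fk}, each of these correlations is at most $\theta'=1-(1-p)^{2d}<1$. Their sum over $u$ is at most the susceptibility $\chi$ of the ferromagnet on $\Z^d$, which is finite for $\beta<\beta_c(d)$~\cite{ABF}. So we may take $\eta_j=\min\{\chi,\theta'j\}$. Theorem~\ref{thm:alo} then gives a spectral gap $\Omega(n^{-1-2\chi})$, uniformly in $J$ and $h$.

Start the dynamics from the product measure with fields $h$. Its density with respect to $\mu$ is at most $\mathrm e^{2\beta dn}$. Hence $O(n^{1+2\chi}(n+\ln(1/\eps)))$ steps reach total variation distance $\eps$. The family $\mathcal L(d,\beta)$ is closed under conditioning, since a fixed site can be kept as an isolated one. The standard reduction from counting to sampling~\cite{JVV} therefore gives an FPRAS.
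\end{proof}

\section{Lower bounds for the square lattice}\label{sec:planar}

Throughout this section $d=2$ and $\beta>\beta_c(2)$. Bars can no longer cross, so we reduce from a planar problem. Planar instances offer no constant gap to absorb the errors of the gadgets, and we need $\delta$ to be polynomially small. Duality supplies this.

\subsection{The planar gadget}

\begin{thm}\label{thm:gadget2}
There are $m_0,C,c>0$ and, for each large $r$, a number $m\in[m_0,1-m_0]$ with the following property. For every rectangle $B$ with a nonempty $r$-separated set of ports, the hypotheses of Lemma~\ref{lem:spins} on $\eps_1$ and $\eps_2$ hold with $R=\lfloor r/2\rfloor$ and $\eps_1=\eps_2=C|B|^2\mathrm e^{-cr}$.
\end{thm}

We use a theorem of Alexander~\cite{Ale}, combined with the exponential decay proved in~\cite{BD}; see also~\cite{BS}. It states the following. For the subcritical random-cluster model on any rectangle of $\Z^2$, with any boundary condition, two sites at distance $j$ are joined by an open path in the rectangle with probability at most $C\mathrm e^{-cj}$.

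A \emph{dual path} in a rectangle $B$ is a sequence of unit squares of $B$ in which consecutive squares share a closed edge. The planar dual of $\phi_B$ is subcritical. Conditioning on the dual edges at the outer face only imposes a boundary condition on the rectangle of unit squares. So for any two unit squares $f,f'$ of any rectangle $B$,
\begin{equation}\label{eq:dual}
\phi_B(f\text{ and }f'\text{ are joined by a dual path})\le C\mathrm e^{-c|f-f'|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gadget2}]
Put $m=\phi_{D_r}(A_0^R)$. Clearly $m\le1-(1-p)^3$. For a lower bound, fix $j_0<R$. Suppose all edges of $D_{j_0}$ are open and $A_0^R$ fails. Then the outer boundary of the cluster of the origin yields a dual path between two squares on the bottom side, one to the left of $-j_0$ and one to the right of $j_0$. By~\eqref{eq:dual}, such a path exists with probability at most $\sum_{i,i'\ge j_0}C\mathrm e^{-c(i+i')}$. This is at most $1/2$ for a large constant $j_0$. The FKG inequality gives $m\ge\frac12\theta^{|E(D_{j_0})|}$.

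\emph{One large cluster.} Suppose two clusters of diameter at least $R$ are distinct, and take a minimal set of closed edges separating them. Its dual is a cycle, which becomes a dual path once the outer face is deleted. Assume this path has diameter at most $R-3$. Then all the separating edges lie in a square $W$ of side $R-1$. Both sides of $B$ are longer than $r$, so $B\setminus W$ is connected. One of the two clusters must then lie in $W$, which is impossible. So there is a dual path of diameter more than $R-3$, and~\eqref{eq:dual} gives the bound on $\eps_1$.

\emph{Independence.} An \emph{arch} is an open path in $D_r\setminus D_R$ joining the two pieces of the bottom side. If there is no arch, some dual path crosses this half-annulus. By~\eqref{eq:dual}, this has $\phi_{D_r}$-probability at most $Cr^4\mathrm e^{-cR}$.

Identify $D_r(u)$ with $D_r$, and let $q_u$ be the $\phi_B$-probability of $A_u^R$ given any states of the edges outside $D_r(u)$. Then $q_u\ge m$ by Fact~\ref{fact:fk}. Now condition $\phi_{D_r}$ on the outermost arch being $\zeta$. The region under $\zeta$ is attached to the rest of $B$ only through $\zeta$, and the conditional measure on this region has $\zeta$ wired. By Fact~\ref{fact:fk}, it gives $A_u^R$ probability at least $q_u$. Hence $m\ge(1-Cr^4\mathrm e^{-cR})q_u$. Since $|B|\ge r^2$, the bound on $\eps_2$ follows.
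\end{proof}

\subsection{Instance construction and proof of Theorem~\ref{thm:2d}}

Finding a maximum independent set is NP-hard in cubic planar graphs~\cite{Moh}. Let $H=(V,E)$ be such a graph, with $N$ vertices. In polynomial time we can find a \emph{visibility representation} of $H$ with integer coordinates $O(N)$~\cite{RT,TT}. In it, the vertices are disjoint horizontal segments. Each edge is a vertical segment that joins the segments of its two ends and whose interior meets no other segment.

Set $K=N^2$, $r=N^4$ and $w=N^8$. Double all coordinates, and then replace each grid point by a $w\times w$ block of sites. The blocks along a vertex segment form a rectangle. So do the blocks strictly inside an edge segment. These rectangles are disjoint, and each edge rectangle faces each of its two vertex rectangles along $w$ lattice edges.

For an integer $0\le K'\le N^3$, we form the following assembly.
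\begin{enumerate}
\item Each edge rectangle has $K$ positive links to one of its vertex rectangles and $K$ negative links to the other.
\item Each vertex rectangle has $K'$ biased ports and $K$ free ports on its left side.
\end{enumerate}
A rectangle has $O(N^3)$ ports, and for large $N$ there is room to choose them $r$-separated. In Theorem~\ref{thm:gadget2} we then have $\eps_1=\eps_2=\mathrm e^{-\Omega(N^4)}$, while $((1-m)/2)^{|P|}=\mathrm e^{-O(N^3)}$. By Lemma~\ref{lem:spins}, every rectangle is an $(m,N^{-2})$-gadget.

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
In the ideal experiment, let $I\subseteq V$ be the set of vertices whose rectangles have phase $+1$, and let $e(I)$ be the number of edges inside $I$. Put $\lambda_0=\ln\cosh(2K\kappa_0)=\Theta(N^2)$. Sum out the edge rectangles as in Section~\ref{sec:proof}, and use $\cut_H(I)=3|I|-2e(I)$. The probability of $I$ is then proportional to
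\[
\exp\big(\lambda|I|-2\lambda_0e(I)\big),\qquad\text{where }\lambda=3\lambda_0-2K'\kappa_1 .
\]

Since $\kappa_1=\Theta(1)$, some $K'\le N^3$ gives $\lambda\in[\lambda_0/2,3\lambda_0/2]$. Consider this $K'$. Deleting an endpoint of an edge inside $I$ raises the exponent by at least $\lambda_0/2$. So does replacing an independent set by a larger one. Hence $I$ is a maximum independent set except with probability $2^N\mathrm e^{-\lambda_0/2}$.

By Hoeffding's inequality, the majority of the free ports of each vertex rectangle equals its phase, except with total probability $N\mathrm e^{-m^2K/2}$. There are $O(N)$ rectangles. By Lemma~\ref{lem:assembly}, these majorities describe a maximum independent set with $\mu$-probability $1-o(1)$.

Given a sampler with error $1/3$, run it for every $K'\le N^3$ and return the largest independent set found. This is a maximum one with probability at least $2/3-o(1)$, so $NP=RP$.

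Finally, suppose we can approximate $Z$ within $\exp(n^{1-\eta})$. Taking disjoint copies, as in the proof of Theorem~\ref{thm:3d}, gives an FPRAS. Our instances have fields in $\{0,-\beta\}$, and conditioning on spins changes each field by at most $4\beta$. So the FPRAS estimates all conditional marginals, which lets us sample the spins one at a time~\cite{JVV}. We have just shown that this implies $NP=RP$.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:threshold} leaves open the single value $\beta=\beta_c(d)$. There the susceptibility is infinite and there is no spontaneous magnetization, so neither of our arguments applies. Our hard instances also use zero couplings to insulate the gadgets from one another. We do not know whether the zero-field threshold is unchanged when every coupling must be $\pm\beta$. Finally, our lower bounds are for worst-case signs. They make no claim about the Edwards--Anderson model with random signs, whose transition is expected to occur at a lower temperature.

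\begin{thebibliography}{99}\small
\bibitem{ABF} M. Aizenman, D. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.
\bibitem{Ale} K. Alexander. Mixing properties and exponential decay for lattice systems in finite volumes. \emph{Ann. Probab.} 32, 2004.
\bibitem{ALO} N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. \emph{FOCS}, 2020.
\bibitem{Bar} F. Barahona. On the computational complexity of Ising spin glass models. \emph{J. Phys. A} 15, 1982.
\bibitem{BD} V. Beffara and H. Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields} 153, 2012.
\bibitem{BK} P. Berman and M. Karpinski. On some tighter inapproximability results. \emph{ICALP}, 1999.
\bibitem{BBCSV} I. Bez\'akov\'a, A. Blanca, Z. Chen, D. \v{S}tefankovi\v{c} and E. Vigoda. Lower bounds for testing graphical models: colorings and antiferromagnetic Ising models. \emph{COLT}, 2019.
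\bibitem{BS} A. Blanca and A. Sinclair. Random-cluster dynamics in $\Z^2$. \emph{Probab. Theory Related Fields} 168, 2017.
\bibitem{Bod} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{EKZ} R. Eldan, F. Koehler and O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} 182, 2022.
\bibitem{GKK} A. Galanis, A. Kalavasis and A. V. Kandiros. On sampling from Ising models with spectral constraints. \emph{RANDOM}, 2024.
\bibitem{GSV} A. Galanis, D. \v{S}tefankovi\v{c} and E. Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.} 25, 2016.
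\bibitem{GJM} L. A. Goldberg, M. Jerrum and C. McQuillan. Approximating the partition function of planar two-spin systems. \emph{J. Comput. System Sci.} 81, 2015.
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GZ} H. Guo and X. Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172, 2026.
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.
\bibitem{Ist} S. Istrail. Statistical mechanics, three-dimensionality and NP-completeness. \emph{STOC}, 2000.
\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{JVV} M. Jerrum, L. Valiant and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem{Ko} K.-I. Ko. Some observations on the probabilistic algorithms and NP-hard problems. \emph{Inform. Process. Lett.} 14, 1982.
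\bibitem{Moh} B. Mohar. Face covers and the genus problem for apex graphs. \emph{J. Combin. Theory Ser. B} 82, 2001.
\bibitem{PY} C. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.} 43, 1991.
\bibitem{Pis} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{RT} P. Rosenstiehl and R. Tarjan. Rectilinear planar layouts and bipolar orientations of planar graphs. \emph{Discrete Comput. Geom.} 1, 1986.
\bibitem{Sev} F. Severo. Slab percolation for the Ising model revisited. arXiv:2312.06831, 2023.
\bibitem{SST} A. Sinclair, P. Srivastava and M. Thurley. Approximation algorithms for two-state anti-ferromagnetic spin systems on bounded degree graphs. \emph{J. Stat. Phys.} 155, 2014.
\bibitem{Sly} A. Sly. Computational transition at the uniqueness threshold. \emph{FOCS}, 2010.
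\bibitem{SS} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.
\bibitem{TT} R. Tamassia and I. Tollis. A unified approach to visibility representations of planar graphs. \emph{Discrete Comput. Geom.} 1, 1986.
\end{thebibliography}

\end{document}
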